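\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\BB}{\mathcal B}
\newcommand{\EE}{\mathcal E}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\LL}{\mathcal L}
\newcommand{\HH}{\mathsf H}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Tightness for dimers]{Tightness of the recentered maximum of the dimer height function}
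\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the maximal height of a uniformly random domino tiling of a board of side $2N$ is
$\frac{\sqrt2}{\pi}\log N-\frac{3}{4\sqrt2\,\pi}\log\log N$, up to an error that is bounded in $L^1$. The same expansion, with the same constants, holds in the generic liquid phases of every doubly periodic planar bipartite dimer model. The proof estimates complex Laplace transforms of the height through a perturbed Kasteleyn matrix. These estimates imply that, once a small noise is added, the multiscale averages of the height around two points have the same law as for the Gaussian free field, up to a density uniformly close to $1$.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the highest point of a random domino tiling. A tiling of a board of side $2N$ is a perfect matching of the grid graph $\{1,\dots,2N\}^2$. We choose one uniformly, and write $\one_e$ for the indicator that it contains the edge $e$. Color $\Z^2$ in black and white, and orient each edge from white to black. The \emph{height function} $h$ is constant on each unit square of $\Omega=(0,2N+1)^2$, vanishes on the lower left square, and satisfies
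\begin{equation}\label{eq-height}
h(\text{left of }e)-h(\text{right of }e)=\one_e-\tfrac14
\end{equation}
for each edge with an endpoint in the board. Up to sign, Thurston's integer height is $4h$. Set $h_N^*=\max_\Omega h$.

Kenyon \cite{Ke01} proved that domino heights in Temperleyan domains converge, as distributions, to the Gaussian free field (GFF). This has been extended in many directions; see for example \cite{BLR,Hu}. For the discrete GFF itself, the first order of the maximum was found in \cite{BDG}. Bramson and Zeitouni \cite{BZ} found the second order and proved tightness, and limit laws followed in \cite{BDZ,BL,DiRZ}. Convergence as a distribution does not transfer any of this to dimers, since the maximum depends on all scales down to the lattice spacing. Set
\[
m_N=\frac{\sqrt2}{\pi}\log N-\frac{3}{4\sqrt2\,\pi}\log\log N .
\]

\begin{theorem}\label{theo-1}
There is a constant $C$ such that, for all $N\ge3$ and $y\geq1$,
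\begin{equation}\label{eq-main}
P(|h_N^*-m_N|\ge y)\le Cy^{-2}.
\end{equation}
In particular, $Eh_N^*=m_N+O(1)$, and $\{h_N^*-Eh_N^*\}_N$ is tight.
\end{theorem}

The constants in $m_N$ do not depend on the lattice. Consider a connected planar bipartite graph with straight edges and positive edge weights. Assume that the graph, the colors and the weights are invariant under a lattice $\LL$ of covolume $\omega$, with equally many black and white vertices in the finite quotient. Let $K(w,b)$ be a real periodic Kasteleyn matrix. Its symbol is the matrix
\[
\hat K(\theta)_{w,b}=\sum_{b'\in b+\LL}K(w,b')e^{i\theta\cdot(b'-w)},
\]
indexed by vertices modulo $\LL$. Let $\LL^*=\{\theta:\theta\cdot\LL\subset2\pi\Z\}$. We assume:
\begin{itemize}
\item[(A)] $\det\hat K$ has exactly two zeros $\theta_+$ and $\theta_-=-\theta_+$ modulo $\LL^*$, and its differential $\R^2\to\mathbb C$ is invertible at both.
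\end{itemize}
By \cite{Ke97,KOS}, there is a translation invariant Gibbs measure on perfect matchings such that, for distinct edges $e_i=w_ib_i$,
\begin{equation}\label{eq-det}
\begin{gathered}
P(\one_{e_1}=\dots=\one_{e_k}=1)=\prod_iK(w_i,b_i)\,\det\big(K^{-1}(b_i,w_j)\big)_{i,j},\\
K^{-1}(b,w)=\frac{\omega}{(2\pi)^2}\int_{\R^2/\LL^*}\hat K(\theta)^{-1}_{b,w}\,e^{i\theta\cdot(b-w)}\,d\theta .
\end{gathered}
\end{equation}
Once the magnetic field is absorbed into the weights, (A) covers all the liquid phases of \cite{KOS}, except the non-generic ones at a real node of the spectral curve. In particular it covers domino and lozenge tilings of the plane with any non-extremal slope. Define $h$ on the faces by \eqref{eq-height}, with $1/4$ replaced by $E\one_e$. This is the usual height minus its mean, up to an additive constant.

\begin{theorem}\label{theo-2}
Assume {\rm(A)}, let $D\subset\R^2$ be bounded, open and nonempty, and set
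\[
h_N^*=\max_{ND}h-\frac1{|ND|}\int_{ND}h .
\]
Then \eqref{eq-main} holds, with $C$ depending only on the weighted graph and on $D$.
\end{theorem}

Both proofs apply equally to $-h$, so the range of the height is $2m_N+O(1)$. We do not prove a limit law.

Carpentier and Le Doussal \cite{CLD} predicted that the behavior established in \cite{BZ} is common to logarithmically correlated fields. For non-Gaussian fields, tightness is known for the circular $\beta$ ensemble \cite{CMN}, the Riemann zeta function \cite{ABR}, Ginzburg--Landau fields \cite{SWZ} and two-dimensional cover times \cite{LS,DRZ,Zh}, among others. For dimers, nearly logarithmic upper bounds on the maximum have been used in the study of Glauber dynamics; see for example \cite{CMT}. We know of no earlier determination even of the leading constant. The Gaussian comparison inequalities used in \cite{BZ} are not available here, and neither are the convexity methods used in \cite{SWZ}.

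The proof has two parts. The first is an estimate on the complex Laplace transform of the averages of $h$ around two points, at all scales at once. The error coming from a scale $s$ is $O(s^{-1/3})$, uniformly in $N$. As in Dub\'edat's work on electric correlators \cite{Du}, we differentiate a Kasteleyn determinant and approximate the inverse matrix by a gauge transformation. The second part turns this estimate into a comparison of probabilities. The relevant events have probability of order $(\log N)^{-3/2}$ even after exponential tilting, whereas the error at the smallest scale does not decay with $N$. The comparison must therefore be multiplicative. We achieve this by adding a noise that is small, but whose density satisfies a pointwise Bernstein inequality. Transforms were used to reach barrier events in \cite{PZ,LP}, and band-limited approximations of indicators in \cite{ABR}. Once the comparison is in place, we use Bramson's truncated moment method \cite{Br78}, as in \cite{BZ}, and we discard the largest scales as in \cite{Ki}.

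Section \ref{sec-prelim} states the Laplace transform estimate, derives the comparison, and introduces the averages. Section \ref{sec-ub} proves the upper bound. Section \ref{sec-lb} reduces the lower bound to two moment estimates, which are proved in Section \ref{sec-mom}. The Laplace transform estimate is proved in Section \ref{sec-plane} for periodic graphs and in Section \ref{sec-board} for the board.

\medskip\noindent
{\bf Notation:} we call the settings of Theorems \ref{theo-1} and \ref{theo-2} \emph{the board} and \emph{the plane}. Constants $c,C>0$ may depend on the weighted graph, on $D$ and on the parameter $\Lambda$ fixed below, and may differ between occurrences. We write $\jb x=1+|x|$ and $d_n(t)=\min(t,n+1-t)$.

\section{Preliminaries and approximations}\label{sec-prelim}

Put $\bar h=h-Eh$ on the board and $\bar h=h$ in the plane. In both cases,
\begin{equation}\label{eq-lip}
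|\bar h(x)-\bar h(y)|\le C\jb{x-y}.
\end{equation}
On the board, $\bar h$ vanishes on the squares touching $\partial\Omega$, and $|Eh|\le C$ by Lemma \ref{lem-mean} below. It therefore suffices to study $\bar h$. In the plane we use the linear coordinates chosen in Section \ref{sec-K}, which only replaces $D$ by a linear image.

\subsection{Laplace transforms}
Fix $\Lambda\ge1$. An \emph{increment of scale $s$ at $z$} is a variable $X=\int\bar h\varphi$, where $\varphi$ is real, smooth and supported in $B(z,\Lambda s)$, and
\[
|\varphi|+s|\nabla\varphi|\le\Lambda s^{-2},\qquad\int\varphi=0 .
\]
On the board we require $s\le N$, $z\in\Omega$ and $\operatorname{supp}\varphi\subset\Omega$, and we waive the condition $\int\varphi=0$ when $\dist(z,\partial\Omega)\le\Lambda s$. The \emph{potential} of $X$ is the solution of $\Delta\psi=\varphi$ that vanishes at infinity, or on $\partial\Omega$. It satisfies
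\begin{equation}\label{eq-pot}
|\nabla^j\psi(x)|\le Cs\,(s+|x-z|)^{-1-j},\qquad j=0,1,2 .
\end{equation}
In the plane this is the usual dipole bound. On the board it follows by odd reflection in the sides of $\Omega$; when $\int\varphi\neq0$, one pairs $\varphi$ with its image in the nearest side.

A \emph{family with cutoff $k_0$} is a finite list $X=(X_i)$ of increments, each located at one of two points $z,z'$. Their scales are $2^{k_i}$ with integers $k_i\ge k_0$, and at most $\Lambda$ of them have any given scale. Under $P^G$, we let $X$ be centered Gaussian with
\begin{equation}\label{eq-cov}
\Cov^G(X_i,X_j)=\frac1\pi\int\nabla\psi_i\cdot\nabla\psi_j=-\frac1\pi\int\psi_i\varphi_j .
\end{equation}
This amounts to replacing $\bar h$ by a GFF with covariance $-(2\pi^2)^{-1}\log|x-y|$ or, on the board, by its Dirichlet version.

\begin{proposition}\label{prop-laplace}
There are constants $k_*\geq2$, $\delta_0\in(0,\frac12)$ and $C$ with the following property. For every family with cutoff $k_0\ge k_*$,
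\[
E\,e^{\lambda\cdot X}=e^{\EE(\lambda)}\,E^Ge^{\lambda\cdot X}
\quad\text{on}\quad\{|\operatorname{Re}\lambda_i|<2\Lambda,\ |\operatorname{Im}\lambda_i|<2\delta_0\text{ for all }i\},
\]
where $\EE$ is holomorphic, $\EE(0)=0$ and $|\partial_i\EE|\le C2^{-k_i/3}$. In particular, $|\EE|\le C2^{-k_0/3}$.
\end{proposition}

The proof is deferred to Sections \ref{sec-plane} and \ref{sec-board}.

\subsection{A Gaussian comparison}
We first construct the noise.

\begin{lemma}\label{lem-noise}
For $\delta>0$ and $n\ge1$, there is a random vector $Y=(Y_t)_{1\le t\le n}$ with the following properties.
\begin{enumerate}
\item[(i)] The variable $\Xi=\max_t\big(|Y_t|-\frac12d_n(t)^{1/4}\big)_+$ satisfies $P(\Xi>x)\le C_\delta x^{-14}$.
\item[(ii)] For bounded measurable $f\ge0$, the function
$F(x)=Ef\big((x_1+\dots+x_t+Y_t)_{t\le n}\big)$
is smooth, and $|\partial^\alpha F|\le\delta^{|\alpha|}F$ for all multi-indices $\alpha$. The same holds when $f$ is a function of two such sequences with independent noises.
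\end{enumerate}
\end{lemma}

\begin{proof}
Let $\kappa$ be the probability density proportional to $\int_{-1}^1\big(\frac{\sin(x+u)}{x+u}\big)^{30}du$. It is comparable to $\jb x^{-30}$ on $\R$. It is also entire, with $|\kappa(x+iy)|\le Ce^{30|y|}\jb x^{-30}$. Cauchy's estimate on a circle of radius $m$ gives a constant $C_\kappa$ such that
\begin{equation}\label{eq-bern}
|\kappa^{(m)}|\le C_\kappa^m\,\kappa\quad\text{on }\R,\qquad m\ge0 .
\end{equation}

Split $\{1,\dots,n\}$ into its left and right halves. Split each half into the blocks on which $2^a\le d_n(t)<2^{a+1}$, and call $a$ the rank of the block. Bisect each block repeatedly, down to single points. This produces a collection of intervals $J$, including the blocks, and we let $a(J)$ be the rank of the block containing $J$. There are at most $2^{a+2}$ intervals of rank $a$, and each point lies in at most $a+1$ of them. Each set $\{u,\dots,n\}$ is the disjoint union of a subcollection $\mathcal D_u$ with at most $a+3$ members of rank $a$, for every $a$. With $\xi_J$ independent of density $\kappa$, put
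\[
Y_t=C_1\sum_{J\ni t}2^{a(J)/20}\xi_J .
\]

Increasing $x_u$ has the same effect as increasing the $\xi_J$ with $J\in\mathcal D_u$. After a change of variables, $\partial_{x_u}$ therefore acts on the joint density $\prod_J\kappa(\xi_J)$ as
$-C_1^{-1}\sum_{J\in\mathcal D_u}2^{-a(J)/20}\partial_{\xi_J}$.
By \eqref{eq-bern}, (ii) holds as soon as $C_1\ge\delta^{-1}C_\kappa\sum_a(a+3)2^{-a/20}$.

For (i), let $\Xi'=\max_J2^{-a(J)/20}|\xi_J|$. A union bound gives $P(\Xi'>x)\le Cx^{-29}$, and
$|Y_t|\le C_\delta\Xi'd_n(t)^{1/8}\le\frac12d_n(t)^{1/4}+C_\delta^2\Xi'^2$.
\end{proof}

Given a family, a \emph{tilt} is a variable $T=\lambda\cdot X$ with all $\lambda_i\in[-\Lambda,\Lambda]$. A \emph{path} is the sequence of partial sums of an ordered sublist of $X$. Noises are always independent of $X$ and of each other, under both $P$ and $P^G$.

\begin{proposition}\label{prop-comp}
There is $\delta>0$ with the following property. In a family with cutoff $k_0\ge k_*$, let $T$ be a tilt, and let $W$ be a path or a pair of paths from disjoint sublists. Let $Y$ be the corresponding noise from Lemma \ref{lem-noise}. Then, uniformly over bounded measurable $f\ge0$,
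\begin{equation}\label{eq-comp}
E\big[e^Tf(W+Y)\big]=\big(1+O(2^{-k_0/3})\big)\,E^G\big[e^Tf(W+Y)\big].
\end{equation}
\end{proposition}

\begin{proof}
Write $T=\lambda\cdot X$ and $\Psi(\zeta)=e^{\EE(\lambda+\zeta)}=\sum_\alpha c_\alpha\zeta^\alpha$. Let $\Psi_k$ be obtained from $\Psi$ by setting $\zeta_i=0$ whenever $k_i>k$. Then $\Psi_{k_0-1}=c_0=1+O(2^{-k_0/3})$. For $k\ge k_0$, the function $\Psi_k-\Psi_{k-1}$ depends on at most $\Lambda(k-k_0+1)$ variables. By Proposition \ref{prop-laplace}, it is bounded by $C2^{-k/3}$ on the polydisc of radius $\delta_0$. Choose $\delta$ so that $(1-\delta/\delta_0)^{-\Lambda}=2^{1/6}$. Cauchy's estimates give
\begin{equation}\label{eq-coef}
\sum_{\alpha\ne0}|c_\alpha|\delta^{|\alpha|}\le C\sum_{k\ge k_0}2^{-k/3}\,2^{(k-k_0+1)/6}\le C2^{-k_0/3}.
\end{equation}

Differentiating the identity $Ee^{T+\zeta\cdot X}=\Psi(\zeta)E^Ge^{T+\zeta\cdot X}$ at $\zeta=0$ shows that
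\begin{equation}\label{eq-series}
E\big[e^TF(X)\big]=\sum_\alpha c_\alpha\,E^G\big[e^T\partial^\alpha F(X)\big]
\end{equation}
for every polynomial $F$. Now let $F(X)$ be the average of $f(W+Y)$ over $Y$. By Lemma \ref{lem-noise}, $|\partial^\alpha F|\le\delta^{|\alpha|}F\le\delta^{|\alpha|}\sup f$. Hence $F$ is the sum of its Taylor series, and \eqref{eq-series} holds for $F$. Indeed, all the sums converge absolutely, by \eqref{eq-coef} and because $X$ is bounded under $P$ and Gaussian under $P^G$. The bound $|\partial^\alpha F|\le\delta^{|\alpha|}F$ and \eqref{eq-coef} now give \eqref{eq-comp}.
\end{proof}

We fix this $\delta$. We will use two standard ballot estimates for a random walk $W$ with standard Gaussian steps; see \cite[Section 6]{Br83}, \cite[Section 3]{Ma} and \cite{CHL}. There is a constant $y_0$ such that, for all $n\ge1$ and $y\ge1$,
\begin{align}
P\big(W_t\le y+2d_n(t)^{1/4}\text{ for }1\le t\le n,\ |W_n|\le y\big)&\le Cy^3n^{-3/2},\label{eq-ballot1}\\
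P\big(W_t\le y_0-2d_n(t)^{1/4}\text{ for }1\le t\le n,\ |W_n|\le y_0\big)&\ge cn^{-3/2}.\label{eq-ballot2}
\end{align}
Set $\BB_n(y)=\{x\in\R^n: x_t\le y+d_n(t)^{1/4}\text{ for all }t,\ |x_n|\le y\}$.

\begin{corollary}\label{cor-ballot}
In Proposition \ref{prop-comp}, suppose that the one or two paths $W^{(j)}$, of lengths $n_j$, are independent standard Gaussian walks under $P^G$. Suppose also that $\Cov^G(W^{(j)}_t,T)=\mu t+O(1)$ for some $\mu$. Then, for $y\ge1$,
\[
E\Big[e^T;\ (W^{(j)}_t-\mu t)_t\in\BB_{n_j}(y)\text{ for all }j\Big]\le Ce^{\Var^G(T)/2}\prod_jy^3n_j^{-3/2}.
\]
\end{corollary}

\begin{proof}
Choose a constant $y_1$ so that each noise has $\Xi\le y_1$ with probability at least $1/2$. Let $f(W+Y)$ be the indicator that each sequence $x_t=W^{(j)}_t+Y^{(j)}_t-\mu t$ satisfies
\[
x_t\le y+y_1+\tfrac32d_{n_j}(t)^{1/4}\ \text{ for all }t,\qquad|x_{n_j}|\le y+y_1+1 .
\]
By independence of the noise, the expectation in the statement is at most $4E[e^Tf(W+Y)]$. Apply \eqref{eq-comp}. Under $P^G$, the factor $e^T$ contributes $e^{\Var^G(T)/2}$ and shifts each path by $\mu t+O(1)$. Conditionally on the noises, \eqref{eq-ballot1} bounds the remaining probability by $C\prod_j(y+\Xi^{(j)})^3n_j^{-3/2}$. Now use Lemma \ref{lem-noise}(i).
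\end{proof}

\subsection{Annulus averages and their covariances}
We choose smooth averages whose Gaussian counterparts are exact random walks. Let $\rho$ be smooth and radial, with integral $1$ and support in $\{1<|x|<3/2\}$. Let $\Phi(r)=\int_{|x|\le r}\rho$. We require
\begin{equation}\label{eq-profile}
\int_1^{3/2}\Phi(1-\Phi)\,\frac{dr}r=0 .
\end{equation}
Such a signed $\rho$ exists, since the integral is positive for monotone $\Phi$ and becomes negative when a large bump is added to $\Phi$. Write
\[
\mathsf G(f,g)=-\iint\log_2|x-y|\,f(x)g(y)\,dx\,dy,\qquad v=-\int\log_2|x|\,\rho(x)\,dx .
\]
By Newton's theorem, $\mathsf G(\rho,\rho)=-\int\log_2r\,d(\Phi^2)$, so \eqref{eq-profile} says that $\mathsf G(\rho,\rho)=v$. By \eqref{eq-profile} and the Cauchy--Schwarz inequality, $0<\int_1^{3/2}\Phi\,dr/r<\log\frac32$. Thus $-\log_2\frac32<v<0$. Using a thin annulus of suitable radius, we can therefore choose a smooth radial probability density $\rho^+\ge0$, supported in $\{1<|x|<3/2\}$, with $\mathsf G(\rho^+,\rho^+)=v$.

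Let $\rho_{k,z}(x)=4^{-k}\rho(2^{-k}(x-z))$ and $c_*=\pi\sqrt{2/\log2}$. Put
\[
\HH_k(z)=c_*\int\bar h\,\rho_{k,z},
\]
and define $\HH_k^+$ in the same way from $\rho^+$. Given $k_0\ge k_*$ and $n\ge1$, set
\[
W_t(z)=\HH_{k_0+n-t}(z)-\HH_{k_0+n}(z)\quad(0\le t<n),\qquad W_n(z)=\HH^+_{k_0}(z)-\HH_{k_0+n}(z).
\]
The steps of $W(z)$ are increments at $z$. On the board, we use these definitions only when the discs involved lie in $\Omega$. If $|z-z'|\le3\cdot2^{k_0+n}$, let $\tau(z,z')$ be the largest $t\le n$ such that $|z-z'|\le3\cdot2^{k_0+n-t}$.

\begin{lemma}\label{lem-cov}
Under $P^G$, the following hold.
\begin{enumerate}
\item[(i)] $W(z)$ is a standard Gaussian walk.
\item[(ii)] If $|z-z'|>3\cdot2^{k_0+n-t}$, then the steps of $W(z)$ after time $t$ are independent of the steps of $W(z')$ after time $t$.
\item[(iii)] If $|z-z'|\le3\cdot2^{k_0+n}$, then $\Cov^G(W_t(z),W_u(z'))=\min(t,u,\tau(z,z'))+O(1)$.
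\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq-cov} and the choice of $c_*$, these covariances are computed with $\mathsf G$. This is also true on the board. There the Green function differs from the logarithm by a function harmonic in each variable, and such a function is annihilated by radial test functions of integral zero.

The potential of $\rho_{l,z}$ is constant on $B(z,2^l)$. Hence $\mathsf G(\rho_{k,z},\rho_{l,z})=v-\max(k,l)$, and the same holds when $\rho^+$ is used at the smallest scale. This gives (i). For two of the averaging kernels supported in disjoint discs, $\mathsf G$ equals $-\log_2|z-z'|$, which gives (ii). In general
$\mathsf G(\rho_{k,z},\rho_{l,z'})=-\log_2\max(2^k,2^l,|z-z'|)+O(1)$,
which gives (iii).
\end{proof}

We center the walks as in \cite{BZ}. Put
\[
\gamma=2\sqrt{\log2},\qquad A_n=\gamma n-\frac3{2\gamma}\log n,\qquad\mu=\frac{A_n}n,\qquad V_t(z)=W_t(z)-\mu t .
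\]
Then $1.3<\mu\le\gamma$, and $A_l=c_*m_N+O(1)$ when $2^l$ is comparable to $N$. Moreover,
\begin{equation}\label{eq-mu}
c\,n^{3t/(2n)}\le4^te^{-\mu^2t/2}\le n^{3t/(2n)}\quad(0\le t\le2n),\qquad n^{t/n}\le1+t\quad(0\le t\le n).
\end{equation}

\subsection{Oscillations and the largest scales}
Let $Q$ be a square of side $2^k$. Let $F$ be $\HH_k$ or $\HH^+_k$, or the difference between one of these and $\HH_l$ with $l>k$. The embedding $W^{2,1}(Q)\subset C(\bar Q)$ bounds $\osc_QF$ by a universal constant times the sum of the averages over $Q$ of $2^{k|\alpha|}|\partial^\alpha F|$, for $|\alpha|=1,2$. By Jensen's inequality,
\begin{equation}\label{eq-sob}
e^{5\osc_QF}\le2\int e^{T'}\,d\nu(T').
\end{equation}
Here $\nu$ is a deterministic probability measure on variables of the form $T'=\pm C2^{k|\alpha|}\partial^\alpha F(x)$ with $x\in Q$. Each $T'$ is a tilt made of at most two increments at the center of $Q$. Its potential is bounded, by \eqref{eq-pot}. So, by \eqref{eq-cov}, its Gaussian variance and its Gaussian covariance with any $W_t(z)$ are $O(1)$.

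We now fix $\Lambda$ large enough that all the families and tilts in this section and the next three are allowed. This choice depends only on $\rho$, $\rho^+$ and $D$.

A square $\QQ$ of side $2^l$, with $l>k_*$, is called \emph{good} on the board if $4\cdot2^l\le\dist(\QQ,\partial\Omega)\le16\cdot2^l$ and $\QQ\subset\Omega$. In the plane every such square is good. Let $\HH_\QQ=0$ on the board. In the plane, let $\HH_\QQ$ be the value of $\HH_l$ at the center of $\QQ$.

\begin{lemma}\label{lem-coarse}
For a good square $\QQ$ of side $2^l$ and $k_*\le k\le l$,
\begin{equation}\label{eq-coarse}
E\exp\Big(5\sup_\QQ|\HH_k-\HH_\QQ|\Big)\le C^{\,l-k+1}.
\end{equation}
In the plane, if $2^l$ is comparable to $N$ and $\QQ$ meets $ND$, then
\begin{equation}\label{eq-avg}
E\Big(\HH_\QQ-\frac{c_*}{|ND|}\int_{ND}h\Big)^2\le C .
\end{equation}
\end{lemma}

\begin{proof}
Divide $\QQ$ into $4^{l-k}$ squares of side $2^k$, and let $x$ be the center of one of them. The variable $\HH_k(x)-\HH_l(x)$ is a sum of $l-k$ increments and has Gaussian variance $l-k$, while $\HH_l(x)-\HH_\QQ$ is a single increment. Applying Proposition \ref{prop-laplace} to the tilts $\pm5(\HH_k(x)-\HH_\QQ)+T'$, with $T'$ as in \eqref{eq-sob}, gives \eqref{eq-coarse}.

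For \eqref{eq-avg}, let $G(x)=\HH_{k_*}(x)-\HH_\QQ$. By \eqref{eq-lip}, it suffices to bound the second moment of the average of $G$ over $ND$. We have $EG(x)=0$. Apply Proposition \ref{prop-laplace} to $\lambda G(x)+\lambda'G(x')$, and use Cauchy's estimate in $(\lambda,\lambda')$. This gives
\[
EG(x)G(x')=\Cov^G(G(x),G(x'))+O(1)=\log_2\frac N{\jb{x-x'}}+O(1),
\]
whose average over $(ND)^2$ is bounded.
\end{proof}

\section{The upper bound}\label{sec-ub}

\begin{proposition}\label{prop-ub}
For a good square $\QQ$ of side $2^l$ and $y\ge0$,
\[
P\Big(c_*\sup_\QQ\bar h-\HH_\QQ\ge A_l+y\Big)\le Ce^{-y}.
\]
\end{proposition}

\begin{proof}
Take $k_0=k_*$ and $n=l-k_*$. By \eqref{eq-lip}, $c_*\bar h\le A_n+V_n+\HH_l+C$ on $\QQ$. In view of \eqref{eq-coarse} with $k=l$, it is enough to show that
\begin{equation}\label{eq-ub}
P\Big(\sup_\QQ V_n>y+1\Big)\le Ce^{-5y/4}.
\end{equation}

Let $b_t=y+d_n(t)^{1/4}$. On the event in \eqref{eq-ub}, there is a first $t\in\{1,\dots,n\}$ with $\sup_\QQ V_t>b_t$. Divide $\QQ$ into $4^t$ squares of side $2^{l-t}$. One of them, say $Q$ with center $x$, satisfies
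\[
V_u(x)\le b_u\quad(1\le u<t),\qquad V_t(x)+\osc_QV_t>b_t .
\]
Let $i=\lfloor V_t(x)-b_t\rfloor\in\Z$. Since $d_n(u)\le d_t(u)+d_n(t)$, we have
\[
(V_u(x))_{u\le t}\in\BB_t(b_t+|i|+1),\qquad V_t(x)+2\osc_QV_t\ge b_t+|i|-2 .
\]
For given $t$, $Q$ and $i$, these two conditions hold with probability at most
\[
Ce^{-\mu^2t-\mu(b_t+|i|)}\,E\Big[e^{\mu W_t(x)+2\mu\osc_QV_t};\ (V_u(x))_{u\le t}\in\BB_t(b_t+|i|+1)\Big].
\]
Since $2\mu<5$, we may use \eqref{eq-sob}. The tilt $T=\mu W_t(x)+T'$ satisfies $\Var^G(T)=\mu^2t+O(1)$, and $\Cov^G(W_u(x),T)=\mu u+O(1)$ for $u\le t$. Corollary \ref{cor-ballot} therefore bounds the last display by
\[
Ce^{-\mu^2t/2}\,t^{-3/2}\,(b_t+|i|+1)^3e^{-\mu(b_t+|i|)} .
\]
By \eqref{eq-mu}, $4^te^{-\mu^2t/2}t^{-3/2}\le C$. Summing over $Q$, $i$ and $t$, and using $\mu>1.3$, gives \eqref{eq-ub}.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorems \ref{theo-1} and \ref{theo-2}]
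In the plane, take $\QQ\supset ND$ with side comparable to $N$, and combine Proposition \ref{prop-ub} with \eqref{eq-avg}.

On the board, consider the maximal dyadic squares in $\Omega$ whose distance to $\partial\Omega$ is at least four times their side. Those of side $2^l$ with $l>k_*$ are good. The others lie within bounded distance of $\partial\Omega$, where $\bar h$ is bounded. Let $2^{l_N}$ be the largest side that occurs; it is comparable to $N$. There are at most $C2^{l_N-l}$ squares of side $2^l$, and $A_{l_N}-A_l\ge l_N-l$ for $l\ge2$. Hence
\[
P\Big(c_*\max_\Omega\bar h\ge A_{l_N}+y+C\Big)\le C\sum_{l\le l_N}2^{l_N-l}e^{-y-(l_N-l)}\le Ce^{-y}.\qedhere
\]
\end{proof}

\section{The lower bound: preliminaries}\label{sec-lb}

\begin{proposition}\label{prop-lb}
Let $\QQ$ be a good square of side $2^l$, and let $\QQ'$ be its $2^{l+1}$-neighborhood. For $1\le y\le cl$,
\[
P\Big(c_*\sup_{\QQ'}\bar h-\HH_\QQ\le A_l-y\Big)\le Cy^{-2}.
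\]
\end{proposition}

This completes the proofs of Theorems \ref{theo-1} and \ref{theo-2}, as follows. We may assume that $N$ is large. Choose a good $\QQ$ with side comparable to $N$. In the plane, choose it so that $\QQ'\subset ND$, and use \eqref{eq-avg}. We obtain $P(h_N^*\le m_N-y)\le Cy^{-2}$ for $y\le c\log N$. By monotonicity in $y$, this extends to $y\le m_N$ with a larger constant. For $y>m_N$ the probability is zero, since $h_N^*\ge0$.

To prove Proposition \ref{prop-lb}, let $M$ be large and let $k_0=\lceil M\rceil$. In particular $k_0\ge k_*$ and $2^{-k_0/3}\le M^{-2}$. Write $l=k_0+n+j$, where $n\ge4$ and $j\ge0$ will be chosen below. Let $\mathcal V$ be the set of centers of the $4^{n+j}$ squares of side $2^{k_0}$ that tile $\QQ$. Give each $z\in\mathcal V$ its own noise $Y(z)$, and let $\Xi(z)$ be the associated variable from Lemma \ref{lem-noise}(i). Put $y_2=y_0+y_1+1$, with $y_0$ from \eqref{eq-ballot2} and $y_1$ from the proof of Corollary \ref{cor-ballot}. Let $f$ be the indicator of
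\[
\{x\in\R^n:\ x_t\le y_2-d_n(t)^{1/4}\text{ for all }t,\ |x_n|\le y_2\}.
\]
Define
\[
\ZZ=\sum_{z\in\mathcal V}e^{\mu V_n(z)}f\big(V(z)+Y(z)\big)\one_{\{\Xi(z)\le M\}}
\]
and
\[
\mathfrak z=\sum_{z\in\mathcal V}E^G\Big[e^{\mu V_n(z)}f\big(V(z)+Y(z)\big)\Big].
\]
For $M\geq y_2+1$, a point $z$ can contribute to $\ZZ$ only on the event
\[
\mathcal A_z=\big\{V_t(z)\le2M-\tfrac12d_n(t)^{1/4}\text{ for }1\le t\le n,\ |V_n(z)|\le2M\big\},
\]
which does not involve the noise.

\begin{proposition}\label{prop-mom}
With constants independent of $M$, $n$ and $j$, we have $\mathfrak z\ge c4^j$ and
\[
E\ZZ\ge(1-CM^{-2})\,\mathfrak z,\qquad E\ZZ^2\le(1+CM^{-2})\,\mathfrak z^2+4^je^{C_2M}.
\]
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop-lb} (assuming Proposition \ref{prop-mom})]
Take $j=\lceil(C_2+1)M\rceil$. Then $n\ge4$ if $M\le cl$. The inequality $P(\ZZ>0)\ge(E\ZZ)^2/E\ZZ^2$ gives $P(\ZZ=0)\le CM^{-2}$. If $\ZZ>0$, then some $\mathcal A_z$ occurs. Since $\rho^+\ge0$, in that case
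\[
c_*\sup_{\QQ'}\bar h\ge\HH^+_{k_0}(z)\ge\HH_{l-j}(z)+A_n-2M .
\]
By \eqref{eq-coarse}, $\inf_\QQ\HH_{l-j}\ge\HH_\QQ-CM$ with probability at least $1-e^{-M}$. Also $A_n\ge A_l-\gamma(k_0+j)\ge A_l-CM$. Taking $M$ to be a small multiple of $y$ finishes the proof.
\end{proof}

\section{Proof of Proposition \ref{prop-mom}}\label{sec-mom}

\subsection{The first moment}
By Lemma \ref{lem-cov}(i) and a Gaussian change of measure, each term of $\mathfrak z$ equals $e^{-\mu^2n/2}Ef(W+Y)$, where $W$ is a standard Gaussian walk. Restricting to $\{\Xi\le y_1\}$ and using \eqref{eq-ballot2}, we find $Ef(W+Y)\ge cn^{-3/2}$. Thus $\mathfrak z\ge c4^j$, by \eqref{eq-mu}.

If the indicators $\one_{\{\Xi(z)\le M\}}$ are removed from $\ZZ$, its mean becomes $(1+O(M^{-2}))\mathfrak z$, by Proposition \ref{prop-comp}. If $f(V(z)+Y(z))=1$ and $\Xi(z)\le2^{i+1}M$, then $V(z)\in\BB_n(2^{i+2}M)$. The noise is independent of the matching. So, by Corollary \ref{cor-ballot}, removing the indicators changes the mean by at most
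\[
C4^{n+j}e^{-\mu^2n/2}n^{-3/2}\sum_{i\ge0}(2^iM)^{-14}(2^iM)^3\le CM^{-2}\mathfrak z .
\]
This proves the bound on $E\ZZ$.

\subsection{The second moment}
First consider the pairs with $|z-z'|>3\cdot2^{k_0+n}$. Drop the restrictions on $\Xi$, and apply Proposition \ref{prop-comp} with $T=\mu W_n(z)+\mu W_n(z')$. The two paths are independent under $P^G$, by Lemma \ref{lem-cov}(ii). These pairs therefore contribute at most $(1+CM^{-2})\mathfrak z^2$.

Each remaining pair contributes at most $e^{4\mu M}P(\mathcal A_z\cap\mathcal A_{z'})$. At most $C4^j4^{2n-\tau}$ pairs have $\tau(z,z')=\tau$. It is therefore enough to show that
\begin{equation}\label{eq-pair}
4^{2n-\tau}P(\mathcal A_z\cap\mathcal A_{z'})\le e^{CM}\exp\big(-c\min(\tau,n-\tau)^{1/4}\big).
\end{equation}

Suppose that $\tau\ge n/2$; this includes the case $z=z'$. Let
\[
T=\mu\big(W_n(z)+W_n(z')-W_\tau(z)\big).
\]
By Lemma \ref{lem-cov}, $\Var^G(T)=\mu^2(2n-\tau)+O(1)$ and $\Cov^G(W_t(z),T)=\mu t+O(1)$. On $\mathcal A_z\cap\mathcal A_{z'}$,
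\[
T\ge\mu^2(2n-\tau)-6\mu M+\tfrac\mu2(n-\tau)^{1/4},\qquad V(z)\in\BB_n(2M).
\]
Corollary \ref{cor-ballot}, for the single path $W(z)$, gives
\[
P(\mathcal A_z\cap\mathcal A_{z'})\le e^{CM}e^{-\mu^2(2n-\tau)/2}\,e^{-\mu(n-\tau)^{1/4}/2}\,n^{-3/2}.
\]
By \eqref{eq-mu}, $4^{2n-\tau}e^{-\mu^2(2n-\tau)/2}\le n^{3/2}(1+n-\tau)^{3/2}$, and \eqref{eq-pair} follows.

Suppose now that $\tau<n/2$. Put $u=\tau+1$ and
\[
T=\mu\big(W_n(z)+W_n(z')\big)-\tfrac\mu2\big(W_u(z)+W_u(z')\big).
\]
Again $\Var^G(T)=\mu^2(2n-\tau)+O(1)$. Under $P^G$, the paths $W_{u+t}(z)-W_u(z)$ and $W_{u+t}(z')-W_u(z')$ are independent standard walks of length $n-u\ge n/4$. Each has covariance $\mu t+O(1)$ with $T$. Split $\mathcal A_z\cap\mathcal A_{z'}$ according to the value of $i=\lfloor-V_u(z)-V_u(z')\rfloor$, which is at least $u^{1/4}-4M-1$. For given $i$,
\[
T\ge\mu^2(2n-u)-4\mu M+\mu i/2 ,
\]
and both paths, after subtracting $\mu t$, lie in $\BB_{n-u}(|i|+5M)$. Corollary \ref{cor-ballot} gives
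\[
P(\mathcal A_z\cap\mathcal A_{z'})\le e^{CM}e^{-\mu^2(2n-\tau)/2}\,n^{-3}\sum_{i\ge u^{1/4}-4M-1}(|i|+5M)^6e^{-\mu i/2}.
\]
Since $4^{2n-\tau}e^{-\mu^2(2n-\tau)/2}\le n^3$, this proves \eqref{eq-pair}, and with it Proposition \ref{prop-mom}. \qed

\section{Proof of Proposition \ref{prop-laplace} in the plane}\label{sec-plane}

\subsection{The inverse Kasteleyn matrix}\label{sec-K}
Let $\sigma=\pm$. By (A), $\hat K(\theta_\sigma)$ has corank one. Let $U_\sigma$ be a right null vector and $U'_\sigma$ a left null (row) vector, the choices for $\sigma=-$ being the conjugates of those for $\sigma=+$. The vector $-iU'_\sigma\nabla\hat K(\theta_\sigma)U_\sigma\in\mathbb C^2$ is a nonzero multiple of $\nabla\det\hat K(\theta_\sigma)$. Its real and imaginary parts are therefore linearly independent. After a linear change of coordinates,
\begin{equation}\label{eq-v}
-iU'_\sigma\nabla\hat K(\theta_\sigma)U_\sigma=v_\sigma:=(1,\sigma i).
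\end{equation}
Exchanging $\theta_+$ and $\theta_-$ if necessary, we may assume that the change preserves orientation. Dot products below are bilinear. For small $k$,
\begin{equation}\label{eq-pole}
\hat K(\theta_\sigma+k)^{-1}=\frac{U_\sigma U'_\sigma}{i\,v_\sigma\cdot k}+B_\sigma(k),\qquad|\partial^\alpha B_\sigma(k)|\le C_\alpha|k|^{-|\alpha|}.
\end{equation}

Choose $\chi_\pm\in C_c^\infty(\R^2)$ whose $\LL^*$-translates together sum to $1$. We require that $\chi_\sigma=1$ near $\theta_\sigma$, and that $\chi_\sigma=0$ near every other zero of $\det\hat K$ in $\R^2$. Then $K^{-1}=K_+^{-1}+K_-^{-1}$, where
\begin{equation}\label{eq-Ks}
K_\sigma^{-1}(b,w)=\frac\omega{(2\pi)^2}\int_{\R^2}\chi_\sigma(\theta)\hat K(\theta)^{-1}_{b,w}\,e^{i\theta\cdot(b-w)}\,d\theta .
\end{equation}
The kernels $KK_\sigma^{-1}$ decay faster than any power, and their sum is the identity. Decompose \eqref{eq-Ks} smoothly into the regions where $|\theta-\theta_\sigma|$ is of order $2^{-j}$. After integration by parts, the two terms of \eqref{eq-pole} contribute $2^{-j}$ and $4^{-j}$, respectively, times $O(\jb{2^{-j}(b-w)}^{-10})$. Once the factor $e^{i\theta_\sigma\cdot(b-w)}$ is removed, a derivative gains a further $2^{-j}$. Summing over $j$ gives
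\begin{equation}\label{eq-asym}
\begin{gathered}
K_\sigma^{-1}(b,w)=U_\sigma(b)U'_\sigma(w)\,e^{i\theta_\sigma\cdot(b-w)}g_\sigma(b-w)+O(\jb{b-w}^{-2}),\\
|g_\sigma(x)|\le C\jb x^{-1},\qquad|\nabla g_\sigma(x)|\le C\jb x^{-2}.
\end{gathered}
\end{equation}

\subsection{Perturbed weights}
Let $\mathcal P$ be a set of at most eight points, and let $r(x)=2^{k_*}+\dist(x,\mathcal P)$. Let $\psi$ be a smooth complex function with
\begin{equation}\label{eq-psi}
|\nabla\psi|\le C_3r^{-1},\qquad|\nabla^2\psi|\le C_3r^{-2},\qquad|\operatorname{Im}\nabla\psi|\le C_3\delta_0r^{-1}.
\end{equation}
Write $q^\perp=(-q_2,q_1)$. For an edge $e=wb$, set
\[
a(e)=\int_w^b(\nabla\psi)^\perp\cdot dx,\qquad K_a(w,b)=K(w,b)e^{a(e)} .
\]
Fix $\eps=1/20$. The integral of $1/r$ along the segment $[x,y]$ is at most $C\log\jb{x-y}$. So, if $\delta_0$ is small,
\begin{equation}\label{eq-phase}
|e^{\pm i(\psi(x)-\psi(y))}|\le\jb{x-y}^\eps,\qquad|e^{\pm i(\psi(x)-\psi(y))}-1|\le C\,\frac{\jb{x-y}^{1+\eps}}{r(x)} .
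\end{equation}

For $q\in\mathbb C^2$, put $\eta_\sigma(q)=q^\perp-i\sigma q$. Then $\eta_\sigma(q)\cdot v_\sigma=0$. By \eqref{eq-v}, we can choose a vector $c_\sigma(q)$, linear in $q$, that solves
\begin{equation}\label{eq-corr}
\hat K(\theta_\sigma)c_\sigma(q)=i\big(\eta_\sigma(q)\cdot\nabla\hat K(\theta_\sigma)\big)U_\sigma .
\end{equation}
Let $J_\sigma(b,w;q)=c_\sigma(q)(b)\,U'_\sigma(w)\,e^{i\theta_\sigma\cdot(b-w)}g_\sigma(b-w)$. Our approximate inverse of $K_a$ is
\[
S(b,w)=\sum_\sigma e^{-i\sigma(\psi(b)-\psi(w))}\Big(K_\sigma^{-1}(b,w)+J_\sigma\big(b,w;\nabla\psi(b)\big)\Big).
\]
It satisfies $|S(b,w)|\le C\jb{b-w}^{-1+\eps}$.

\begin{lemma}\label{lem-inv}
If $k_*$ is large and $\delta_0$ is small, depending on $C_3$, then $K_a$ has a right inverse $G$ with
\begin{equation}\label{eq-GS}
|G(b,w)-S(b,w)|\le C\big(r(b)^{-1+2\eps}+r(w)^{-1+2\eps}\big)\jb{b-w}^{-1+\eps}.
\end{equation}
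Moreover, there are linear forms $L_e$ on $\mathbb C^2$, periodic in $e$ and independent of $\psi$, such that for each edge $e=wb$,
\begin{equation}\label{eq-local}
K_a(w,b)G(b,w)=K(w,b)K^{-1}(b,w)+L_e(\nabla\psi(w))+O\big(r(w)^{-4/3}\big).
\end{equation}
\end{lemma}

\begin{proof}
The constants in this proof do not depend on $k_*$.

\emph{Step 1: the error kernel.} For an edge $xb$,
\[
a(xb)-i\sigma(\psi(b)-\psi(x))=\eta_\sigma(\nabla\psi(x))\cdot(b-x)+O(r(x)^{-2}).
\]
Hence, for white vertices $x$ and $y$,
\begin{equation}\label{eq-KS}
(K_aS)(x,y)=\sum_\sigma e^{-i\sigma(\psi(x)-\psi(y))}\Big(KK_\sigma^{-1}(x,y)+I_\sigma\big(x,y;\nabla\psi(x)\big)+O\Big(\frac{1}{r(x)^{2}\jb{x-y}}\Big)\Big),
\end{equation}
where
\[
I_\sigma(x,y;q)=\sum_bK(x,b)\Big(\eta_\sigma(q)\cdot(b-x)\,K_\sigma^{-1}(b,y)+J_\sigma(b,y;q)\Big).
\]
Insert \eqref{eq-asym} and replace $g_\sigma(b-y)$ by $g_\sigma(x-y)$. The leading terms cancel by \eqref{eq-corr}, so $|I_\sigma(x,y;q)|\le C|q|\jb{x-y}^{-2}$. Together with \eqref{eq-phase}, this shows that $R=\mathrm{Id}-K_aS$ satisfies $|R|\le C\bar R$, where
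\[
\bar R(x,y)=r(x)^{-1}\jb{x-y}^{-2+\eps}+r(x)^{-2}\jb{x-y}^{-1+\eps}.
\]

\emph{Step 2: the Neumann series.} The function $r$ is comparable to $r(y)$ on $B(y,r(y)/2)$. Over any ball of radius $t\ge2$, the sums of $r^{-1}$ and $r^{-2}$ are $O(t)$ and $O(\log t)$. Summing over dyadic shells around $y$, we get
\begin{equation}\label{eq-Rsum}
\sum_x\bar R(x,y)\le Cr(y)^{-1+2\eps}.
\end{equation}
Let $m(b,y)=\jb{b-y}^{-1+\eps}$. Treating separately the cases $|x-b|\ge|b-y|/2$ and $|x-b|<|b-y|/2$, we find
\[
m(b,x)\bar R(x,y)\le Cm(b,y)\big(\bar R(x,y)+\bar R(x,b)\big).
\]
Let $\tilde m(b,y)=(r(b)^{-1+2\eps}+r(y)^{-1+2\eps})\,m(b,y)$. By \eqref{eq-Rsum}, the product of kernels satisfies
\[
m\bar R\le C\tilde m\le C2^{-k_*/2}m .
\]
For large $k_*$, the series $G=\sum_{j\ge0}SR^j$ therefore converges absolutely, and $\sum_{j\ge1}|S||R|^j\le C\tilde m$. This gives $K_aG=\mathrm{Id}$ and \eqref{eq-GS}.

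\emph{Step 3: the expansion on an edge.} Let $e=wb$, $\varrho=r(w)$ and $q=\nabla\psi(w)$. Splitting the sum at $|x-w|=\varrho/2$ and using \eqref{eq-Rsum}, we obtain
\[
\sum_{j\ge2}|SR^j(b,w)|\le C\sum_x\tilde m(b,x)\bar R(x,w)\le C\varrho^{-2+3\eps}.
\]
In the same way, the terms of $SR(b,w)=\sum_xS(b,x)R(x,w)$ with $|x-w|>\varrho^{1/2}$ contribute $O(\varrho^{-3/2+\eps})$.

For the other terms we linearize. Let $K_1$, $S_1$ and $R_1$ be the derivatives at $t=0$ of $K_a$, $S$ and $R$ for the function $\psi(x)=t\,q\cdot x$. These are periodic kernels, linear in $q$:
\begin{align*}
K_1(x,b')&=q^\perp\cdot(b'-x)\,K(x,b'),\\
S_1(b',y)&=\sum_\sigma\big(-i\sigma\,q\cdot(b'-y)\,K_\sigma^{-1}(b',y)+J_\sigma(b',y;q)\big),\\
R_1(x,y)&=-(KS_1+K_1K^{-1})(x,y)=\sum_\sigma\big(i\sigma\,q\cdot(x-y)\,KK_\sigma^{-1}(x,y)-I_\sigma(x,y;q)\big).
\end{align*}
In particular, $|R_1(x,y)|\le C|q|\jb{x-y}^{-2}$. For $|x-w|\le\varrho^{1/2}$, \eqref{eq-psi} and \eqref{eq-KS} give
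\[
S(b,x)=K^{-1}(b,x)+O(\varrho^{-1}),\qquad R(x,w)=R_1(x,w)+O\big(\varrho^{-2}\jb{x-w}^{-1}\big).
\]
Thus $SR(b,w)=K^{-1}R_1(b,w)+O(\varrho^{-4/3})$. On the edge $e$, we also have $S=K^{-1}+S_1+O(\varrho^{-2})$ and $K_a=K+K_1+O(\varrho^{-2})$. This proves \eqref{eq-local}, with
\[
L_e(q)=K_1(w,b)K^{-1}(b,w)+K(w,b)\,(S_1+K^{-1}R_1)(b,w).\qedhere
\]
\end{proof}

The next lemma is the source of the universal constants in $m_N$.

\begin{lemma}\label{lem-resp}
For $q,q'\in\mathbb C^2$,
\[
\sum_{e=wb\ \mathrm{mod}\ \LL}q'^\perp\cdot(b-w)\,L_e(q)=\frac\omega\pi\,q\cdot q' .
\]
\end{lemma}

\begin{proof}
We work with symbols, and take derivatives in the sense of distributions. Put $p=q^\perp$ and $p'=q'^\perp$. The kernel $K_1$ has symbol $-ip\cdot\nabla\hat K$. By the Hausdorff--Young inequality, $\hat R_1\in L^s$ for all $s<\infty$. Also $\hat K^{-1}\in L^s$ for all $s<2$. So $K^{-1}R_1$ has the integrable symbol $\hat K^{-1}\hat R_1$. Consider
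\[
\Theta=\hat S_1+\hat K^{-1}\hat R_1+ip\cdot\nabla(\hat K^{-1}).
\]
Since $R_1=-(KS_1+K_1K^{-1})$, the distribution $\Theta$ vanishes away from $\theta_\pm$. Near $\theta_\sigma$, the symbol $\hat S_1$ equals $\sigma q\cdot\nabla(\hat K^{-1})$ plus an integrable function. By \eqref{eq-pole}, $\Theta$ agrees there, up to an integrable function, with
\[
i\eta_\sigma(q)\cdot\nabla\frac{U_\sigma U'_\sigma}{i\,v_\sigma\cdot k}
=\pi\big(\eta_\sigma(q)\cdot v_{-\sigma}\big)U_\sigma U'_\sigma\,\delta_{\theta_\sigma}
=2\pi(p\cdot v_{-\sigma})U_\sigma U'_\sigma\,\delta_{\theta_\sigma}.
\]
Here we used $\eta_\sigma(q)\cdot v_\sigma=0$ and the formula $\bar\partial(1/z)=\pi\delta$. Hence $\Theta$ is exactly the sum of these two point masses.

The sum in the lemma equals
\[
\frac\omega{(2\pi)^2}\int\tr\Big[-\big((p'\cdot\nabla)(p\cdot\nabla)\hat K\big)\hat K^{-1}-i(p'\cdot\nabla\hat K)\big(\Theta-ip\cdot\nabla(\hat K^{-1})\big)\Big].
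\]
The terms without $\Theta$ add up to $-p\cdot\nabla\tr[(p'\cdot\nabla\hat K)\hat K^{-1}]$. This is the derivative of a periodic function, so it integrates to zero. By \eqref{eq-v}, what remains is
\[
\frac\omega{2\pi}\sum_\sigma(p\cdot v_{-\sigma})(p'\cdot v_\sigma)=\frac\omega\pi\,p\cdot p'=\frac\omega\pi\,q\cdot q' .\qedhere
\]
\end{proof}

\subsection{Differentiating the determinant}\label{sec-diff}
Let $\mathcal P=\{z,z'\}$ and $\psi=\sum_i\lambda_i\psi_i$. Summing \eqref{eq-pot} over the scales gives \eqref{eq-psi}, with $C_3$ depending only on $\Lambda$. Write $a=\sum_i\lambda_ia_i$ accordingly.

Assume first that the $\psi_i$ have compact support. By Green's formula on each face,
\begin{equation}\label{eq-green}
\lambda\cdot X=\int\bar h\,\Delta\psi=\sum_ea(e)(\one_e-E\one_e).
\end{equation}
The matrix $\Pi=K_a-K$ has finitely many nonzero entries. Expanding $\prod_e(1+(e^{a(e)}-1)\one_e)$ and using \eqref{eq-det}, we get
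\[
E\,e^{\sum_ea(e)\one_e}=\det(\mathrm{Id}+\Pi K^{-1}).
\]
Each column of $G-K^{-1}+K^{-1}\Pi G$ is annihilated by $K$ and tends to zero at infinity. Its Fourier transform is supported at $\theta_\pm$, so the column vanishes. Thus $G=K^{-1}(\mathrm{Id}-\Pi G)$, and $\mathrm{Id}-\Pi G$ is the inverse of $\mathrm{Id}+\Pi K^{-1}$. Consequently $Ee^{\lambda\cdot X}\ne0$ on the convex domain of Proposition \ref{prop-laplace}, and
\begin{equation}\label{eq-deriv}
\partial_i\log Ee^{\lambda\cdot X}=\sum_{e=wb}a_i(e)\Big(K_a(w,b)G(b,w)-K(w,b)K^{-1}(b,w)\Big).
\end{equation}

Let $X_i$ have scale $s$, and say that it is located at $z$. Insert \eqref{eq-local} into \eqref{eq-deriv}. The error terms contribute at most
\[
C\sum_ws\,(s+|w-z|)^{-2}\,r(w)^{-4/3}\le Cs^{-1/3}.
\]
By Lemma \ref{lem-resp}, the main terms form a Riemann sum for $\pi^{-1}\int\nabla\psi_i\cdot\nabla\psi$. By \eqref{eq-pot} and \eqref{eq-psi}, the error in this approximation is $O(s^{-1}\log s)$. Since $\pi^{-1}\int\nabla\psi_i\cdot\nabla\psi=\partial_i\log E^Ge^{\lambda\cdot X}$, this proves the proposition for compactly supported potentials.

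The argument used only \eqref{eq-pot}. In general, we may therefore apply it to $\chi(\cdot/L)\psi_i$, where $\chi\in C_c^\infty(\R^2)$ equals $1$ near the origin and $L$ is large. This changes $\varphi_i$ by a function of size $O(L^{-3})$, with integral zero and support in a ball of radius $O(L)$; here the family is fixed as $L\to\infty$. By \eqref{eq-det} and \eqref{eq-asym}, edge covariances decay quadratically, so $E(h(x)-h(0))^2\le C\jb x$. Together with \eqref{eq-lip}, this shows that the change in $X_i$ is bounded and tends to zero in probability. The Laplace transforms and the Gaussian covariances converge, and the bounds on $\EE$ pass to the limit. \qed

\section{Proof of Proposition \ref{prop-laplace} on the board}\label{sec-board}

We unfold the board into a torus. Let $K(w,b)$ be $1$ on horizontal edges and $i$ on vertical edges. Its restriction $K_\Omega$ to the board is a Kasteleyn matrix \cite{Ka}. The symbol is $2\cos\theta_1+2i\cos\theta_2$, with zeros $\theta_\sigma=(\pi/2,\sigma\pi/2)$ modulo $\LL^*$. The normalization \eqref{eq-v} holds with $U_\sigma=1$ and $U'_\sigma=1/(2i)$, and we may take $c_\sigma=0$. In Section \ref{sec-plane}, the assumption that $K$ is real was used only to obtain \eqref{eq-v}.

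Let $L=4N+2$ and $\T=\Z^2/L\Z^2$. Distances are now measured on the torus. The points $\theta_\sigma$ are centers of cells of the grid $(2\pi/L)\Z^2$. Hence $K$ is invertible on $\T$, and $K_\T^{-1}=\sum_\sigma K_{\sigma,\T}^{-1}$, where $K^{-1}_{\sigma,\T}$ is the Riemann sum of \eqref{eq-Ks} over this grid. In the dyadic decomposition of \eqref{eq-Ks}, the pieces with $2^j\ge CL$ miss the grid. For the other pieces, the Riemann sum is the periodization of the integral, by Poisson summation. It follows that
\begin{equation}\label{eq-torus}
K_{\sigma,\T}^{-1}(b,w)=e^{i\theta_\sigma\cdot(b-w)}g^\T_\sigma(b-w),\qquad|\nabla^jg_\sigma^\T(x)|\le C\jb x^{-1-j}\quad(j=0,1).
\end{equation}
It also follows that, on $[-L/2,L/2]^2$, the function $g_\sigma^\T$ differs from its planar analogue by $O(L^{-1})$, and its gradient by $O(L^{-2})$.

Let $\iota_1$ and $\iota_2$ be the reflections that change the signs of $x_1$ and $x_2$. Extend the potentials $\psi_i$ to smooth functions on the torus that are odd under both. Let $\mathcal P$ consist of $z$, $z'$ and their reflected images. Then $\psi=\sum_i\lambda_i\psi_i$ satisfies \eqref{eq-psi}.

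Lemma \ref{lem-inv} hol on $\T$, with $K_\T^{-1}$ in \eqref{eq-local} and with the same forms $L_e$. Indeed, Steps 1 and 2 use only \eqref{eq-torus} and the rapid decay of $KK^{-1}_{\sigma,\T}$. In Step 3, replacing the torus kernels by the planar ones changes $K^{-1}$, $S_1$ and $R_1$ by $O(L^{-1})$, $O(\varrho^{-1}L^{-1})$ and $O(\varrho^{-1}L^{-2})$, respectively. These errors are allowed there, because $\varrho\le CL$.

Since $\psi$ is odd, $K_a$ commutes with the reflections, and so does its inverse $G$. Odd functions vanish on $\partial\Omega$. The restriction of $K_a$ to the board is therefore invertible, with inverse
\begin{equation}\label{eq-images}
\sum_\iota\sgn(\iota)\,G(b,\iota w),\qquad\iota\in\{\mathrm{id},\iota_1,\iota_2,\iota_1\iota_2\},
\end{equation}
where $\sgn(\iota)=\det\iota$. Identity \eqref{eq-green} still holds, because $\bar h$ vanishes near $\partial\Omega$. By Kasteleyn's formula, $Ee^{\sum_ea(e)\one_e}$ is the ratio of the determinants of $K_a$ and $K$ on the board. Hence $Ee^{\lambda\cdot X}\ne0$, and
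\begin{equation}\label{eq-deriv2}
\partial_i\log Ee^{\lambda\cdot X}=\sum_\iota\sgn(\iota)\sum_{e=wb}a_i(e)\Big(K_a(w,b)G(b,\iota w)-K(w,b)K_\T^{-1}(b,\iota w)\Big),
\end{equation}
where $e$ runs over the edges of the board. Let $X_i$ have scale $s$ and be located at $z$. Write
\[
u(w)=s\,(s+|w-z|)^{-2},\qquad D_w=1+\dist(w,\partial\Omega).
\]
On a ball of radius $t$, sum first along lines parallel to a side of $\Omega$, and then across them. The sum of $r^{-1+2\eps}D_w^{-1+\eps}$ over the ball is then seen to be $O(t^{3\eps})$, and that of $D_w^{-1+\eps}$ to be $O(t^{1+\eps})$. Therefore
\begin{equation}\label{eq-bdry}
\sum_{w\in\Omega}u(w)\Big(r(w)^{-1+2\eps}+(s+|w-z|)^{-1}\Big)D_w^{-1+\eps}\le Cs^{-1+3\eps}.
\end{equation}

As in Section \ref{sec-diff}, the term $\iota=\mathrm{id}$ in \eqref{eq-deriv2} equals $\pi^{-1}\int_\Omega\nabla\psi_i\cdot\nabla\psi+O(s^{-1/3})$. The error in the Riemann sum due to the cells along $\partial\Omega$ is covered by \eqref{eq-bdry}.

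For $\iota\ne\mathrm{id}$, we have $\jb{b-\iota w}\ge cD_w$ and $r(\iota w)=r(w)$. By \eqref{eq-GS}, the expression in parentheses in \eqref{eq-deriv2} equals
\[
K(w,b)\sum_\sigma\big(e^{-i\sigma(\psi(w)-\psi(\iota w))}-1\big)K^{-1}_{\sigma,\T}(b,\iota w)+O\big(r(w)^{-1+2\eps}D_w^{-1+\eps}\big).
\]
The error is again covered by \eqref{eq-bdry}. For $\iota=\iota_1\iota_2$, the main term vanishes, since $\psi(\iota w)=\psi(w)$.

For $\iota=\iota_j$, fix $\sigma$ and the direction $\zeta=b-w$. Up to a constant factor, we must sum
\[
(-1)^{w_j}\,\phi(w),\qquad\phi(w)=a_i(w,w+\zeta)\,\big(e^{-2i\sigma\psi(w)}-1\big)\,g^\T_\sigma(w+\zeta-\iota_jw).
\]
The sign alternates under $w\mapsto w+(1,1)$, so we sum by parts in that direction. Apply \eqref{eq-phase} to the pair $w,\iota_jw$, and use \eqref{eq-pot} and \eqref{eq-torus}. This gives
\[
|\phi(w+(1,1))-\phi(w)|\le Cu(w)\big(r(w)^{-1}+(s+|w-z|)^{-1}\big)D_w^{-1+\eps}.
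\]
Next to $\partial\Omega$, where $\psi=O(1/r)$, we have $|\phi|\le Cu/r$. By \eqref{eq-bdry}, the sum is $O(s^{-1+3\eps})$. This completes the proof of Proposition \ref{prop-laplace}. \qed

\medskip
It remains to justify replacing $h$ by $\bar h$ on the board.

\begin{lemma}\label{lem-mean}
On the board, $|Eh|\le C$.
\end{lemma}

\begin{proof}
Along $\partial\Omega$, the height is deterministic and bounded, since its increments alternate in sign along each side. By symmetry, it suffices to consider a square whose nearest side is $\{x_1=0\}$, at distance $d$. Join it to that side by a horizontal path. The path crosses vertical edges $wb$ at $x_1=t$, for $t=1,\dots,d$. Write $b-w=(0,\nu_t)$, with $\nu_t=\pm1$. By \eqref{eq-images} with $a=0$, the increment of $Eh$ across such an edge is
\[
-\nu_t\Big(i\sum_\iota\sgn(\iota)K_\T^{-1}(b,\iota w)-\tfrac14\Big).
\]
In the plane, $K(w,b)K^{-1}(b,w)=1/4$ by symmetry. The term $\iota=\mathrm{id}$ is thus $1/4+O(1/L)$. The terms $\iota_2$ and $\iota_1\iota_2$ are $O(1/d)$, by \eqref{eq-torus}. These contribute $O(1)$ in total. For $\iota_1$, we have $b-\iota_1w=(2t,\nu_t)$ and $e^{i\theta_\sigma\cdot(2t,\nu_t)}=(-1)^ti\sigma\nu_t$. Up to sign, its contribution is
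\[
\sum_\sigma\sigma\sum_{t\le d}(-1)^tg_\sigma^\T(2t,\nu_t),
\]
which is bounded, by \eqref{eq-torus} and summation by parts.
\end{proof}

\end{document}
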